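\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{hypothesis}[equation]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
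\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sO}{\mc O}
\newcommand{\sHom}{\mc{H}om}

\title{Prime divisors on noncommutative affine surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14A22, 16K40, 16P90, 16S38; Secondary: 14H52, 16W60}
\keywords{Noncommutative surfaces, Artin's conjecture, quadratic growth, valuations, Sklyanin algebras}

\begin{document}

\begin{abstract}
Artin's conjecture predicts which division rings arise from finitely generated domains of Gelfand-Kirillov dimension two. Apart from those that are finite over their centres, the rings on his list are all built from a commutative curve, although no curve appears in the hypotheses. In this paper we construct such a curve from the growth condition alone.

\smallskip\noindent
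{\bf Theorem A:} {\it Let $A$ be a finitely generated complex domain of quadratic growth that satisfies no polynomial identity. Then the quotient division ring of $A$ is a dense subring of a matrix ring over $\CC(X)((t^{-1};\sigma))$ in which $A$ is unbounded. Here $X$ is a curve of genus at most one and $\sigma\in\Aut X$ has infinite order.}

\smallskip\noindent
When $X$ has genus one, which is the generic case, we prove the conjecture for $A$: \emph{its quotient division ring is either $\CC(X)(t;\sigma)$ or a Sklyanin division ring.} No noetherian or homological assumptions are made.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%
\section{Introduction}

The classification of noncommutative surfaces has two parts. One must list the possible function skew fields, and then describe the surfaces with a given function skew field. For the first part there is a conjecture of Artin \cite{Ar}. In the form given in \cite[Section~10]{StV}, it concerns the quotient division ring $D=\Fr(A)$ of a finitely generated domain $A$ of Gelfand-Kirillov dimension two. It asserts that $D$ is (1) finite over its centre, or (2) the quotient ring of an Ore extension of the function field of a curve, or (3) a Sklyanin division ring.

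A good deal is known about the second part of the problem in case (3). In particular, Rogalski, Sierra and Stafford \cite{RSS1,RSS2} have developed a theory of blowups and minimal models for \emph{elliptic algebras}. These are graded domains $T$ with a central element $g\in T_1$ for which $T/gT$ is a twisted homogeneous coordinate ring of an elliptic curve. In that theory the curve is part of the data, and it is the main tool. A general domain comes with no curve, and its associated graded rings need be neither noetherian nor semiprime. So the first part of the problem begins with the following question.

\medskip
\centerline{\em Does a noncommutative surface have a curve at infinity, and what does that curve say about it?}
\medskip

We recall the commutative picture. An affine surface has curves at infinity, because one can normalise a projective closure. They define discrete valuations of the function field at which some regular function has a pole. If the curve at infinity is elliptic, ample and contained in the smooth locus, then by the Enriques classification the surface is rational or ruled over that curve. Valuations are also the birational invariants that Artin uses in \cite{Ar}, where they are called prime divisors. The aim of this paper is to prove noncommutative versions of both commutative statements.

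To state them we need some definitions. We work over $\CC$. An algebra $A$ has \emph{at most quadratic growth} if it is generated by a finite dimensional subspace $V\ni1$ with $\dim V^n=O(n^2)$. If $\sigma$ is an automorphism of a field $K$, then $K((t^{-1};\sigma))$ is the division ring of series $\sum_{i\le n}f_it^i$ with $tf=\sigma(f)t$. A set of matrices over it is \emph{bounded} if the $t$-degrees of their entries are bounded above.

\begin{theorem}\label{ithm:A}
{\rm (See Theorem~\ref{thm:divisor}.)}
Let $A$ be a domain of at most quadratic growth that is not PI. Then, for some $r\geq1$, the division ring $\Fr(A)$ embeds as a dense subring of $M_r\bigl(K((t^{-1};\sigma))\bigr)$ in such a way that $A$ is unbounded. Here $(K,\sigma)$ is one of the following:
\begin{enumerate}
\item $K=\CC(E)$ for an elliptic curve $E$, and $\sigma$ is a translation of infinite order;
\item $K=\CC(z)$ and $\sigma(z)=qz$, where $q$ is not a root of unity;
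\item $K=\CC(z)$ and $\sigma(z)=z+1$.
\end{enumerate}
\end{theorem}

Thus, after completion and up to matrices, $\Fr(A)$ always agrees with a division ring on Artin's list. In case (1) we say that $A$ has an \emph{elliptic divisor at infinity}, and in that case we can remove both the completion and the matrices. The ring $\CC(E)(t;\sigma)$ has an automorphism $\theta$ of order two that acts on $E$ as $-1$ and sends $t$ to $t^{-1}$. We call the fixed ring $\CC(E)(t;\sigma)^\theta$ a \emph{Sklyanin division ring}. By work of Van den Bergh these are the function skew fields of Sklyanin algebras (see \cite{VB1,Ar,StV}), but only the description as a fixed ring is used here.

\begin{theorem}\label{ithm:B}
{\rm (See Theorem~\ref{thm:elliptic}.)}
In case {\rm(1)} of Theorem~\ref{ithm:A} one has $r=1$, and $\Fr(A)$ is isomorphic to $\CC(E)(t;\sigma)$ or to $\CC(E)(t;\sigma)^\theta$. In particular, Artin's conjecture holds for $A$.
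\end{theorem}

Applying these results to $A=R[g^{-1}]_0$ gives a graded version, in which nothing is assumed about $R/gR$.

\begin{corollary}
Let $R$ be a finitely generated connected graded domain that is not PI, with $\dim R_n=O(n^2)$ and a nonzero central element $g\in R_1$. Then the conclusions of Theorems~\ref{ithm:A} and~\ref{ithm:B} hold for the function skew field $Q_{gr}(R)_0$.\qed
\end{corollary}

The closest earlier results are those of Artin and Stafford \cite{AS,AS2}, who attach a curve to a \emph{graded} domain, or semiprime Goldie algebra, of quadratic growth. In the ungraded case Bell \cite{Be} proved that $A$ is primitive or PI. We use both results. Rains \cite{Ra} studies filtered deformations of a given twisted homogeneous coordinate ring of a vector bundle on an elliptic curve. Algebras of that kind appear halfway through the proof of Theorem~\ref{ithm:B}.

Here is the idea behind Theorem~\ref{ithm:A}. A simple $A$-module $M$ has linear growth, so one may picture it as a half-line. Moving far out along it and passing to a limit gives a module $T$ that looks like a whole line, defined over a large extension field. The projective space $\PP(V^j)$ has dimension of order $j^2$, while the cokernels of its elements on $T$ have dimension only $O(j)$. A degree count on curves in $\PP(V^j)$ then forces some element $y$ to have a kernel on $T$ (Section~\ref{KEY}). As a result, the upper half of $T$ is controlled by the finitely many coefficients of $y$. By Poincar\'e recurrence, the elements $y$ found at different places along the line are Galois conjugate, and this produces a semilinear translation (Section~\ref{PERIODIC}). That translation plays the role of $t^{-1}$. The curve is extracted from it in Section~\ref{DIVISORS}.

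For Theorem~\ref{ithm:B} we first enlarge $A$ inside $\Fr(A)$ until its associated graded ring is essentially a twisted homogeneous coordinate ring (Section~\ref{ELLIPTIC}). The new algebra can be reduced modulo $p$, where it becomes an order on a commutative surface. A ruling of that surface provides a commutative subfield which lifts to characteristic zero (Section~\ref{REDUCTION}), and this subfield determines $\Fr(A)$ (Section~\ref{SKLYANIN}).

Finally, we emphasise that the full conjecture is not proved here. In cases (2) and (3) of Theorem~\ref{ithm:A} we determine only the completion of $\Fr(A)$. Remark~\ref{rem:final} explains what is missing.

%%%%%%%%%%%%%%%%%
\section{Generalities}\label{GEN}

In this section we fix notation and collect the ring-theoretic results that will be quoted. Modules are right modules unless we say otherwise. The following is assumed throughout.

\begin{hypothesis}
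The $\CC$-algebra $A$ is a domain that is not PI. It is generated by a subspace $V\ni1$ with $\dim V^n\le\gamma n^2$ for all $n\geq1$. Thus $A$ is an Ore domain, and we put $D=\Fr(A)$.
\end{hypothesis}

\begin{theorem}\label{thm:cited}
\begin{enumerate}
\item {\rm(\cite[Theorem~2.5]{KL}, \cite{SSW})} A finitely generated algebra has either at most linear or at least quadratic growth. In the first case it is PI.
\item {\rm(\cite[Theorem~1.1]{Be})} A finitely generated prime Goldie algebra of quadratic growth over an uncountable field is primitive or PI.
\item {\rm(\cite[Theorem~0.1]{AS})} If $S$ is a finitely generated connected graded complex domain of GK-dimension at most two, then $Q_{gr}(S)_0$ is a finitely generated field of transcendence degree at most one.
\item {\rm(\cite{IS}, \cite{GS})} A semiprime algebra of finite GK-dimension with ACC on left and right annihilators is Goldie. A $\ZZ$-graded prime Goldie ring has a graded simple, graded artinian ring of homogeneous fractions.
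\item {\rm(Microlocalisation, \cite{AVV})} Let $R$ be a ring with a separated $\ZZ$-filtration and let $\mc S$ be a denominator set of homogeneous elements of $\gr R$. Then there is a filtered homomorphism from $R$ to a complete filtered ring that induces the map $\gr R\to(\gr R)\mc S^{-1}$ on associated graded rings.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:linear}
If $0\ne y\in V^j$ with $j\geq1$, then the image of $V^n$ in $A/yA$ has dimension at most $4\gamma jn$. In particular, every proper factor ring of $A$ is PI.
\end{lemma}

\begin{proof}
Let $W$ be a complement to $V^n\cap yA$ in $V^n$. The sum $\sum_{0\le i\le n/j}y^iW$ is direct and lies in $V^{2n}$, so $(n/j)\dim W\le4\gamma n^2$. The last statement follows from Theorem~\ref{thm:cited}(1).
\end{proof}

By Theorem~\ref{thm:cited}(1,2), $A$ has a faithful simple module $M=m_0A$. As $\CC$ is uncountable, $\End M=\CC$ and $A$ is not a division ring. So $M$ is a proper factor of $A$, and the subspaces $M_n=m_0V^n$ satisfy $n+1\le\dim M_n=O(n)$.

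\begin{lemma}\label{lem:kernel}
If $0\neq y\in V^j$, then the kernel of $y$ on $M$ has dimension at most $4\gamma j$.
\end{lemma}

\begin{proof}
By the density theorem, $s$ independent elements of the kernel define a surjection $A/yA\to M^s$. For some $c$, the image of $V^{n+c}$ contains $M_n^s$ for all $n$. Hence $s(n+1)\le4\gamma j(n+c)$ for all $n$.
\end{proof}

\begin{notation}
Fix a countable algebraically closed subfield $k\subset\CC$ over which $A$, $V$, $M$ and $m_0$ are defined, and write $A_k$, $V_k$ for the $k$-forms. For a field $K\supseteq k$ put $A_K=A_k\otimes_kK$ and $V_K=V_k\otimes_kK$. As $k$ is algebraically closed, $A_K$ is a domain, and the bound in Lemma~\ref{lem:linear} holds for it.
\end{notation}

A \emph{local skew field} is a division $\CC$-algebra $F$ that is complete for a discrete valuation trivial on $\CC$. We write $\deg$ for the negative of the valuation, so that $\gr F=\Delta[t,t^{-1};\sigma]$ with $\Delta$ a division ring and $\deg t=1$. The degree of a matrix over $F$ is the largest degree of an entry, and its \emph{symbol} is its image in $M_r(\gr F)$. A subalgebra of $M_r(F)$ is bounded if and only if it stabilises a lattice in the space $F^r$ of row vectors.

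\begin{lemma}\label{lem:normalform}
Let $F$ be a local skew field for which $\Delta$ is the function field of a curve. Then $\Delta$ lifts to a subfield of $F$, and the following hold.
\begin{enumerate}
\item If $\sigma$ has infinite order then $F\cong\Delta((t^{-1};\sigma))$. An element of degree zero with nonconstant symbol $u$ is conjugate to $u$, and the centraliser of $u$ is $\Delta$.
\item If $\sigma$ has order $e$, then $F$ has dimension $e$ over a local skew field $F^0$ with $\gr F^0=\Delta[t^e,t^{-e}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\CC$-algebra $\Delta$ has Hochschild dimension one, so it lifts along nilpotent extensions and hence lifts to $F$. Each $F_{\le n}/F_{\le m}$ is now a module of finite length over the commutative ring $\Delta\otimes\Delta$. Its simple factors are the $\Delta t^i$, and $\Delta t^i\cong\Delta t^j$ only if $\sigma^i=\sigma^j$. Primary decomposition gives the isomorphism in (1). In (2) it gives a $\ZZ/e$-grading of $F$, and we take for $F^0$ the part of degree zero. The remaining assertions of (1) follow term by term, since $\sigma^i(u)\neq u$ for $i\ne0$.
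\end{proof}

%%%%%%%%%%%%%%%%%
\section{Some key lemmas}\label{KEY}

In this section we construct limits of the module $M$ and show that torsion is dense in them. We work over $k$, and $M$ denotes its $k$-form.

\begin{definition}
Let $K\supseteq k$ be a field. A \emph{Tate module} is an $A_K$-module $T$ with an increasing filtration by subspaces $L_n$, for $n\in\ZZ$, such that $T=\bigcup L_n=\varprojlim T/L_n$, each $L_{n+1}/L_n$ is finite dimensional, and $L_nV_K\subseteq L_{n+1}$. Note that each $L_n$ is linearly compact.
\end{definition}

Let $\Omega=\beta\NN\smallsetminus\NN$ be the compact space of nonprincipal ultrafilters on $\NN$, with the shift homeomorphism $\omega\mapsto\omega+1$. Let $\mu$ be a weak limit point of the uniform measures on the intervals $[1,N]$. This is a shift-invariant Radon probability measure on $\Omega$. The sequence $\dim M_i/M_{i-1}$ extends to a function $w:\Omega\to\NN\cup\{\infty\}$, which is integrable because $M$ has linear growth. By Birkhoff's ergodic theorem, almost every $\omega$ is \emph{good}, meaning that $\sum_{|i|\le n}w(\omega+i)=O(n)$.

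Fix a good $\omega$. Let $K=k^{\NN}/\omega$, an uncountable algebraically closed field. Inside the ultrapower of $M$, consider the ultraproducts $M_{\omega+n}=\prod_iM_{i+n}/\omega$ for $n\in\ZZ$. Define
\[
T=\varprojlim_m\Bigl(\bigcup_nM_{\omega+n}\Bigr)/M_{\omega-m},\qquad L_n=\varprojlim_mM_{\omega+n}/M_{\omega-m}.
\]
Then $T$ is a Tate module over $K$, with
\begin{equation}\label{eq:gen}
L_{n+1}=L_nV_K\neq L_n\qquad\text{and}\qquad\dim L_n/L_{-n}=O(n).
\end{equation}
Replacing $\omega$ by $\omega+s$ changes neither $K$ nor $T$, but replaces $L_n$ by $L_{n+s}$.

\begin{lemma}\label{lem:fredholm}
Let $0\ne y\in V_K^j$. Then $\dim L_{n+j}/L_ny\le4\gamma j+\dim L_{n+j}/L_n$ for all $n$, and $T/Ty$ is finite dimensional. If $Z$ is a closed submodule of $T$, then $Zy$ is open in $Z$.
\end{lemma}

\begin{proof}
If $0\neq y'\in V_k^j$, then Lemma~\ref{lem:kernel} shows that $\{v\in M:vy'\in M_i\}$ has dimension at most $4\gamma j+\dim M_i$. Passing to the ultraproduct, the kernel of $y:L_n/L_m\to L_{n+j}/L_{m+j}$ has dimension at most $4\gamma j+\dim L_{m+j}/L_m$ for all $m\le n$. Put $Z_n=Z\cap L_n$. Counting dimensions gives
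\[
\dim\frac{Z_{n+j}}{Z_ny+Z_{m+j}}\ \le\ 4\gamma j+\dim\frac{Z_{n+j}}{Z_n}+\Bigl(\dim\frac{L_{m+j}}{L_m}-\dim\frac{Z_{m+j}}{Z_m}\Bigr).
\]
The bracket vanishes if $Z=T$. In general it is bounded along a sequence $m\to-\infty$, by \eqref{eq:gen}. Since $Z_ny$ is linearly compact, it is closed, and the first and last assertions follow. The second holds because $\dim L_{n+j}/L_n$ is bounded along a sequence $n\to\infty$.
\end{proof}

The next lemma is the heart of the argument. It generalises the fact that a pencil of square matrices has a singular member.

\begin{lemma}\label{lem:pencil}
Let $(T',L'_n)$ be a Tate module over an uncountable algebraically closed field $K\supseteq k$. Suppose that there is a constant $c$ with $\dim L'_j/L'_0y\le cj$ for all $j\geq1$ and all $0\ne y\in V_K^j$. If $T'$ is a torsionfree $A_K$-module, then $L'_0$ is finite dimensional.
\end{lemma}

\begin{proof}
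By Theorem~\ref{thm:cited}(1) we may fix $j$ so that $P=\PP(V_K^j)$ has dimension greater than $cj$. For $y\in P$ put
\[
q_s(y)=\dim L'_j/(L'_0y+L'_{-s}).
\]
These functions are upper semicontinuous, increase with $s$ and are bounded by $cj$. For an irreducible closed subset $Y\subseteq P$, let $q(Y)$ be the generic value of $q_s$ on $Y$ for $s\gg0$. Start from $P$, and pass to a prime divisor with larger $q$ for as long as this is possible. As $\dim P>cj$, we arrive at some $Y$ of positive dimension that has no such divisor. The points of $Y$ where some $q_s$ exceeds $q(Y)$ then lie in a countable union of closed subsets of codimension at least two. A very general curve section of $Y$ avoids them. Let $X$ be its normalisation, and let $\mc N$ be the pullback to $X$ of $\sO_P(-1)$, say of degree $-\ell<0$.

For $s\gg0$ we have $q_s=q(Y)$ at every point of $X$. So multiplication gives an exact sequence of vector bundles
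\[
0\to\mc K_s\to(L'_0/L'_{-s-j})\otimes\mc N\to(L'_j/L'_{-s})\otimes\sO_X\to\mc Q\to0,
\]
in which $\mc Q$ does not depend on $s$. Thus $\deg\mc K_s=\deg\mc Q-\ell\dim L'_0/L'_{-s-j}$.

Now fix $n>0$. For $y\in X$, the closed subspaces $\{v\in L'_0:vy\in L'_{-s}\}$ have zero intersection, since $T'$ is torsionfree. By linear compactness they lie in $L'_{-n}$ for $s\gg0$. Some large $s$ works for infinitely many $y$, and so $\mc K_s\subseteq(L'_{-n}/L'_{-s-j})\otimes\mc N$ for that $s$. The quotient by $\mc K_s$ embeds in a trivial bundle, and so has degree at most zero. This says that $\ell\dim L'_0/L'_{-n}\le\deg\mc Q$. As $n$ was arbitrary, $L'_0$ is finite dimensional.
\end{proof}

\begin{proposition}\label{prop:dense}
The torsion submodule of $T$ is dense. Hence there exists $0\neq y\in A_K$ whose kernel on $L_1$ maps onto $L_1/L_0$.
\end{proposition}

\begin{proof}
Let $Z$ be the closure of the torsion submodule. Suppose that $vy\in Z$, where $v\in T$ and $y\ne0$. As $Zy$ is open in $Z$, we have $vy=zy+z'$ with $z\in Z$ and $z'$ torsion. Then $v-z$ is torsion, and so $v\in Z$. Thus $T/Z$ is torsionfree. By Lemma~\ref{lem:fredholm} and \eqref{eq:gen}, it satisfies the hypotheses of Lemma~\ref{lem:pencil}. Therefore the image of $L_n$ in $T/Z$ has dimension $O(n)$. Since $A_K$ has superlinear growth, every element of $T/Z$ is torsion, and so $Z=T$. Finally, by the Ore condition, any finite set of torsion elements is killed by a single nonzero $y$.
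\end{proof}

\begin{proposition}\label{prop:recur}
One can choose $\omega$, an element $0\ne y\in A_K$ and an infinite set $\Sigma\subseteq\NN$ with the following property. For each $s\in\Sigma$ there exist $y_s\in A_K$ and $\tau_s\in\Aut(K/k)$ such that $\tau_s(y_s)=y$ and the kernel of $y_s$ on $L_{s+1}$ maps onto $L_{s+1}/L_s$.
\end{proposition}

\begin{proof}
For an irreducible closed subvariety $Y\subseteq\PP(V_k^j)$, let $\Omega_Y$ be the set of good $\omega$ for which the element in Proposition~\ref{prop:dense} can be taken in $Y(K)$. For $m\in\NN$, let $N_m$ be the set of $i$ for which some $y'\in Y(k)$ satisfies
\[
M_{i+1}=M_i+\{v\in M_{i+1}:vy'\in M_{i-m}\}.
\]
By a diagonal argument, a good $\omega$ lies in $\Omega_Y$ if and only if it contains every $N_m$. So $\Omega_Y$ is measurable.

There are only countably many $Y$, and so some $\Omega_Y$ has positive measure. Take $Y$ minimal with this property. Then $\Omega^*=\Omega_Y\smallsetminus\bigcup_{Y'\subsetneq Y}\Omega_{Y'}$ also has positive measure. By Poincar\'e recurrence there exists $\omega\in\Omega^*$ with $\omega+s\in\Omega^*$ for infinitely many $s$. The corresponding points $y_s\in Y(K)$ are all generic over $k$. Once one coordinate has been normalised to $1$, they are therefore conjugate under $\Aut(K/k)$.
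\end{proof}

%%%%%%%%%%%%%%%%%
\section{Periodicity}\label{PERIODIC}

We keep $T$ and $K$ as in Proposition~\ref{prop:recur}, and use them to map $A$ into a matrix ring over a local skew field. The space $T/L_0$ is only a module up to errors of finite rank, so we begin by formalising this.

\begin{definition}
An \emph{almost module} is a $K$-vector space $U$ with a $K$-algebra map from $A_K^{op}$ to $\End_K(U)$ modulo the operators of finite rank. Equivalently, it is an $A_K$-module in the category of vector spaces modulo finite dimensional spaces. So almost modules form an abelian category. We choose operators on $U$ lifting a basis of $V_k$, with $1$ lifted to the identity. Then $WV$ makes sense for any subspace $W\subseteq U$, and subobjects are represented by the subspaces $W$ with $\dim WV/W<\infty$.

We call $U$ \emph{inert} if it is a union of finite dimensional $V$-stable subspaces. We call $U$ \emph{linear} if it is equipped with an exhaustive filtration $U_0\subseteq U_1\subseteq\cdots$ such that $\dim U_n=O(n)$ and $U_{n+1}=U_nV$ for $n\gg0$. Neither notion depends on the lifts. The inert objects form a Serre subcategory, and we write $\mc C$ for the quotient category.
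\end{definition}

A quotient of a linear object is linear, and a linear object that is inert is finite dimensional. It follows that a morphism $f:U\to U'$ in $\mc C$ between linear objects is represented by a $K$-linear map such that all $f(uv)-f(u)v$, for $u\in U$ and $v\in V_k$, lie in one inert subobject of $U'$. By induction on $n$, there are then an integer $c$ and an inert subobject $I$ with
\[
f(U_n)\subseteq U'_{n+c}+I\qquad\text{for }n\gg0.
\]
The infimum of such $c$ is the \emph{degree} of $f$. It is subadditive under composition. The same definitions apply to morphisms that are semilinear for some $\tau\in\Aut(K/k)$, since these are morphisms out of the twist $U^\tau$.

\begin{lemma}\label{lem:simple}
Let $U$ be linear. Then $U$ has finite length in $\mc C$. If $U$ is simple in $\mc C$ and has no nonzero endomorphism of negative degree, then $\End_{\mc C}(U)=K$.
\end{lemma}

\begin{proof}
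Take a chain of subobjects with $\ell$ factors, none of them inert, and choose lifts that preserve the chain. Each factor contains a vector $u$ for which $uV^n$ has dimension greater than $n$ in that factor, for all $n$. So $\dim U_{n+c}\geq\ell n$ for some $c$, which bounds $\ell$.

Now let $H_c$ be the space of endomorphisms of degree at most $c$, and let $f_1,\dots,f_m\in H_c$ be independent modulo $H_{c-1}$. Choose one inert subobject $I$ that serves for all of them. For $n\gg0$ they induce maps
\[
U_n/U_{n-1}\to(U_{n+c}+I)/(U_{n+c-1}+I).
\]
If a linear combination induces zero for one large $n$, then it does so for all larger $n$, because $U_{n+1}=U_nV$. It then lies in $H_{c-1}$. Hence $m\le\dim(U_n/U_{n-1})\dim(U_{n+c}/U_{n+c-1})$ for all large $n$. By linear growth, the right hand side is bounded along a subsequence. So $H_c/H_{c-1}$ is finite dimensional. If $H_{-1}=0$ and $U$ is simple, then $\End_{\mc C}(U)$ is a division algebra of countable dimension over the uncountable algebraically closed field $K$, and so equals $K$.
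\end{proof}

\begin{proposition}\label{prop:shift}
There is an infinite dimensional linear object $U$ that has a semilinear automorphism $\pi$ in $\mc C$ of negative degree, and on which each nonzero element of $A_k$ has finite dimensional cokernel.
\end{proposition}

\begin{proof}
By \eqref{eq:gen}, $T/L_0$ is linear and not inert. Let $U'$ be a quotient of it that is simple in $\mc C$, and let $U'_n$ be the image of $L_n$. The statement about cokernels holds for $U'$ and its twists, by Lemma~\ref{lem:fredholm}.

Put $N=A_K/yA_K$ and $N(s)=A_K/y_sA_K$, filtered by the images of the $V_K^n$. These are linear, by Lemma~\ref{lem:linear}. For $s\in\Sigma$, choose finitely many $v_i\in L_{s+1}$ that are killed by $y_s$ and span $L_{s+1}/L_s$. They define morphisms $f_i:N(s)\to U'$. By \eqref{eq:gen} and induction, $L_{s+n}\subseteq L_s+\sum v_iV_K^n$. Therefore
\begin{equation}\label{eq:cover}
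U'_{s+n}\subseteq U'_s+\sum_if_i(N(s)_n)\qquad\text{for all }n.
\end{equation}
In particular, $U'$ is a quotient of $N(s)$ in $\mc C$, and so its twist by $\tau_s$ is a quotient of $N$. As $N$ has finite length, infinitely many of these twists are isomorphic to one of them, say $U$. After shrinking $\Sigma$, we obtain $\tau_s$-semilinear isomorphisms $\psi_s:U'\to U$ for all $s\in\Sigma$.

If $U$ has a nonzero endomorphism of negative degree, we take it for $\pi$. Otherwise $\Hom_{\mc C}(N,U)$ is finite dimensional, by Lemma~\ref{lem:simple}. So the degrees of its elements are bounded above, say by $c$. This applies to the morphisms $\psi_sf_i\tau_s^{-1}$, and \eqref{eq:cover} gives $\deg\psi_s\le c-s$. Hence $\pi=\psi_s\psi_{s_0}^{-1}$ has negative degree for $s_0$ fixed and $s\gg0$.
\end{proof}

Call a $\CC$-algebra map $A\to M_r(F)$, where $F$ is a local skew field, \emph{admissible} if its image is unbounded and every nonzero element of $A_k$ maps to a unit.

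\begin{proposition}\label{prop:admissible}
There exists an admissible homomorphism.
\end{proposition}

\begin{proof}
Let $U$ and $\pi$ be as in Proposition~\ref{prop:shift}, with $\pi$ semilinear for $\tau$. Represent $\pi$ and its inverse by maps $\pi,\pi':U\to U$. After altering them by maps with values in an inert subobject, we may assume that $\pi U_n\subseteq U_{n-1}$ and $\pi'U_n\subseteq U_{n+c}$ for all $n$, where $U_{-1}=0$. Choose an inert subobject $I$ that contains the image of $\pi\pi'-1$ and all $\pi(uv)-\pi(u)v$ for $v\in V_k$. Say $IV\subseteq I+U_{n_0}$. By induction, each $I_h=\sum_{i\le h}\pi^iI$ is inert and satisfies $I_hV\subseteq I_h+U_{n_0}$. So $J=\bigcup I_h$ is a $\pi$-stable subobject.

We claim that $\overline U=U/J$ is infinite dimensional. If not, $J+U_n=U$ for some large $n$, and so $U_{n+1}\subseteq I_h+U_n$ for some $h$. Then $I_h+U_n$ is $V$-stable and therefore equals $U$. This is impossible, as $U$ is not inert.

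On $\overline U$ the map $\pi$ is surjective and locally nilpotent. Suppose that $u_1,\dots,u_m\in U$ represent independent elements of its kernel. The elements $\pi'^iu_j$ for $i\le n$ are independent modulo $J$ and lie in $U_{cn+O(1)}$, so $m$ is bounded. Put $O=K[[\pi;\tau]]$ and $F_0=K((\pi;\tau))$. We have shown that $\overline U$ is a divisible torsion $O$-module with finite socle. Thus $\overline U\cong(F_0/O)^r$ for some $r\geq1$, and
\[
\varprojlim(\overline U,\pi)=\{(u_i)_{i\geq0}:\pi u_{i+1}=u_i\}\cong F_0^r.
\]

Let $x\in A_k$, and lift it to an operator $\xi$ on $\overline U$. The commutator $[\xi,\pi]$ has finite rank, so $\pi^e\xi$ commutes with $\pi$ for $e\gg0$. Let $x$ act on the inverse limit by $(u_i)\mapsto(\pi^e\xi u_{i+e})$. This is $F_0$-linear and independent of $\xi$ and $e$, and it defines a homomorphism $A_k\to M_r(F_0)$. The resulting almost module $F_0^r/O^r$ is $\overline U$. A nonzero $x$ has finite dimensional cokernel on $\overline U$, so its matrix is invertible. If $A_k$ stabilised a lattice $\Lambda$, then the spaces $\pi^{-n}\Lambda/O^r$ would show that $\overline U$ is inert, which is false.

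Finally, put $F=\Fr(K\otimes_k\CC)((\pi;\tau\otimes1))$ and extend the map $\CC$-linearly to $A\to M_r(F)$.
\end{proof}

%%%%%%%%%%%%%%%%%
\section{Prime divisors}\label{DIVISORS}

The skew field just constructed is far too large. In this section we cut it down and prove Theorem~\ref{ithm:A}.

\begin{definition}
A \emph{prime divisor at infinity} of $A$ is an embedding of $D$ as a dense subring of $M_r(F)$, for a local skew field $F$, under which $A$ is unbounded.
\end{definition}

The name is justified by the next lemma. We will often use the fact that elements with linearly independent symbols are linearly independent. In particular, if homogeneous elements of $\gr A$ lift to $V^j$, then their products of length at most $n$ span a space of dimension at most $\gamma j^2n^2$.

\begin{lemma}\label{lem:order}
Let $D\subseteq M_r(F)$ be a prime divisor at infinity, with $\gr F=\Delta[t,t^{-1};\sigma]$, and put $B=\gr A$.
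\begin{enumerate}
\item Given finite dimensional graded subspaces $Z,Z'\subset\gr F$, there are nonzero homogeneous $f\in\gr F$ of arbitrarily large degree with $M_r(ZfZ')\subseteq B$.
\item $\Delta$ is the function field of a curve.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The spaces $M_r(Z)$ and $M_r(Z')$ are spanned by finitely many homogeneous units. By density, these are the symbols of elements $w_i$ and $w'_j$ of $D$. Choose nonzero $c,c'\in A$ with all $w_ic$ and $c'w'_j$ in $A$. If $x\in A$ has large degree, then so does $cxc'$. Its symbol $b$ satisfies $M_r(Z)\,b\,M_r(Z')\subseteq B$, and we take for $f$ any nonzero entry of $b$.

(2) Let $B^\flat$ be the span of the homogeneous $f\in\gr F$ of positive degree with $M_r(\CC f)\subseteq B$. It is closed under multiplication. By (1), any finite subset of $\Delta$ consists of ratios of elements of $B^\flat$. So $\Delta$ is a field of transcendence degree at most one, by Theorem~\ref{thm:cited}(3). If $\Delta=\CC$ then $F$ is commutative and $A$ is PI. Hence there are $a,b\in B^\flat$ of the same degree with $ab^{-1}\notin\CC$. Suppose that they lift to $V^j$. Put $S=\CC\langle a,b\rangle$ and $\Delta_0=Q_{gr}(S)_0$, which is a finitely generated field.

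Let $\delta_1,\dots,\delta_s\in\Delta$ be independent over $\Delta_0$, and choose $f$ with all $\delta_if\in B^\flat$. The sum $\sum S\delta_if$ is direct, and the words of length $n$ in $a$ and $b$ span a space of dimension greater than $n$. Thus $sn^2/2\le\gamma(jn+O(1))^2$ for all $n$, and so $[\Delta:\Delta_0]\le2\gamma j^2$.
\end{proof}

The first step of the next proof is a version of Langton's method \cite{La}. The second step resembles the construction of valuations by microlocalisation in \cite{Ard}.

\begin{proposition}\label{prop:extract}
If there is an admissible homomorphism $A\to M_r(F)$, then $A$ has a prime divisor at infinity. If moreover $\gr F=\CC(z)[t,t^{-1};z\mapsto z+1]$, then the divisor can be chosen so that its automorphism $\sigma$ has infinite order.
\end{proposition}

\begin{proof}
As $A$ is finitely generated, it is unbounded on some composition factor of the $(F,A)$-bimodule $F^r$. So we may assume that $F^r$ is irreducible. The image of $A$ contains $A_k$, which is not PI. Hence $A$ acts faithfully, by Lemma~\ref{lem:linear}.

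\emph{Step 1: a filtration with semiprime associated graded ring.} Let $e_1,\dots,e_r$ be the standard basis of $F^r$. Consider the functions $\alpha:F^r\to\mathbb R\cup\{-\infty\}$ with $\max\alpha(e_i)=0$ that satisfy
\[
\alpha(v+v')\le\max(\alpha(v),\alpha(v')),\qquad\alpha(fv)=\deg f+\alpha(v),\qquad\alpha(vx)\le\alpha(v)+\deg x
\]
for $f\in F$ and $x\in A$. They form a nonempty set, which is compact for pointwise convergence. By irreducibility, each is finite on nonzero vectors, so is a norm. Put $\nu_\alpha(x)=\sup_v(\alpha(vx)-\alpha(v))$. By compactness and Zorn's lemma, we can choose $\alpha$ so that the function $\nu=\nu_\alpha$ on $A$ is minimal for the pointwise order.

Every norm on $F^r$ has an orthogonal basis \cite[\S1]{BT}. If the basis vectors have norms $\alpha_i$, then $\nu(x)=\max(\deg x_{ij}+\alpha_j-\alpha_i)$. All the terms in this maximum lie in a fixed finite union of cosets of $\ZZ$. The ring $G=\gr_\nu A$ acts faithfully on $\gr_\alpha F^r$, and so embeds in a matrix ring over $\gr F$.

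Suppose that $G$ has a graded ideal $\mf n\ne0$ with $\mf n^2=0$. Then $P=(\gr_\alpha F^r)\mf n$ is $G$-stable and is killed by $\mf n$. Choose an orthogonal basis, part of which lifts a basis of $P$, and decrease the norms of that part by a small $\varepsilon>0$. The only terms in the formula for $\nu(x)$ that increase are those going from $P$ to its complement. As $P$ is stable, none of these attained the maximum, and so no $\nu(x)$ increases. If the symbol of $x$ lies in $\mf n$, the maximum was attained only by terms going from the complement to $P$, and so $\nu(x)$ decreases. After renormalising by a constant, this contradicts minimality. So $G$ is semiprime.

Apply to the $\alpha_i$ a $\mathbb Q$-linear map from $\mathbb Q+\sum\mathbb Q\alpha_i$ to $\mathbb Q$ that fixes $1$ and moves each $\alpha_i$ very little. This does not change the ring $G$. So, after rescaling, we may assume that $\nu$ takes integer values.

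\emph{Step 2: microlocalisation.} By Theorem~\ref{thm:cited}(4), $G$ is Goldie. Let $\mf P_1,\dots,\mf P_s$ be those minimal primes for which $G/\mf P_i$ has elements of arbitrarily large degree. There is at least one, since $A$ is unbounded. The annihilator of $\mf P_i$ contains a homogeneous element that is regular modulo $\mf P_i$. Hence the homogeneous elements that are regular modulo $\mf P_i$ form a denominator set, with localisation $Q_{gr}(G/\mf P_i)$. Let $A\to\mc Q_i$ be the corresponding microlocalisation.

The function $\nu$ is bounded above on the kernel $I$ of $A\to\prod\mc Q_i$. If $I\neq0$ and $\Lambda\subset F^r$ is a lattice, then $\Lambda I$ is bounded and $A$-stable, and it spans $F^r$ by irreducibility. This is impossible, so $I=0$. As $A$ is a domain, it embeds in one of the $\mc Q_i$, which we call $\mc Q$. Write $\mf P$ for the corresponding prime. The ring $\gr\mc Q$ is graded simple artinian, with infinitely many nonzero components. Lifting matrix units gives $\mc Q\cong M_{r'}(F')$ for a local skew field $F'$, and $A$ is unbounded in $\mc Q$.

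The subring generated by $A$ and the inverses of those elements of $A$ that are units in $\mc Q$ is dense, since it has the same associated graded ring as $\mc Q$. So $F'^{r'}$ is an irreducible $(F',A)$-bimodule. Its $A$-torsion submodule is a sub-bimodule. It is proper, because otherwise one nonzero element of $A$ would kill a basis. So it is zero, and every nonzero element of $A$ is a unit in $\mc Q$. This gives the prime divisor.

\emph{Step 3: the order of $\sigma$.} Suppose that $\gr F$ is as in the last sentence of the statement, and that the automorphism attached to $F'$ has finite order. By Lemma~\ref{lem:order}(2), $G/\mf P$ is then a prime PI ring whose centre has transcendence degree two. The annihilator of $\mf P$ maps injectively onto a nonzero ideal of $G/\mf P$. So $G$ contains commuting, algebraically independent, homogeneous elements $z_1,z_2$ of the same nonzero degree.

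Restrict to the Fitting component of $\gr_\alpha F^r$ on which $z_1$ is invertible. On each homogeneous piece, $z_2z_1^{-1}$ is a $\CC(z)$-linear operator. Multiplying a power of $z_1$ by a nonzero power of $t$ gives a bijection of that piece which commutes with this operator, and which is semilinear for $z\mapsto z+n$ for some $n\neq0$. Hence the characteristic polynomial of $z_2z_1^{-1}$ has coefficients in $\CC$. There are only finitely many pieces up to multiplication by $t$, so $z_1$ and $z_2$ are algebraically dependent. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:divisor}
The algebra $A$ has a prime divisor at infinity $D\subseteq M_r\bigl(\Delta((t^{-1};\sigma))\bigr)$, where $\Delta$ is the function field of a curve and $\sigma$ has infinite order. Consequently, Theorem~\ref{ithm:A} holds.
\end{theorem}

\begin{proof}
The pairs listed in Theorem~\ref{ithm:A} are the only function fields of curves with an automorphism of infinite order. By Propositions~\ref{prop:admissible} and~\ref{prop:extract}, there is a prime divisor at infinity $D\subseteq M_r(F)$. If its automorphism has infinite order, then Lemmas~\ref{lem:order} and~\ref{lem:normalform}(1) finish the proof. If not, we blow up a very general point of the curve, as follows.

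By Lemma~\ref{lem:normalform}(2) we may assume that $\gr F$ is commutative, at the cost of increasing $r$ and losing density. Let $\varpi\in F$ have degree $-1$. Each element of $F$ is uniquely a series $\sum f_j\varpi^j$ with $f_j\in\Delta$. Write
\[
\varpi^{\pm1}f\varpi^{\mp1}=f+\sum_{j\geq i}\delta_j^\pm(f)\varpi^j,
\]
where $i\geq1$ and $\delta_i^+\neq0$. Such an $i$ exists because $F$ is not commutative, and $\delta_i^+$ is a derivation. Expanding $\varpi^{\pm1}ff'$ shows, by induction on $j$, that $\delta_j^\pm$ is a differential operator of order at most $j/i$.

The ring $\Fr(A_k)$ is countable. So there is a point $p$ of the curve at which all the $\delta_j^\pm$ are regular, $\delta_i^+$ does not vanish, and every nonzero coefficient of every entry of every element of $\Fr(A_k)$ is a unit. Let $x$ be a local parameter at $p$, scaled so that $\delta_i^+(x)(p)=1$. The series with coefficients in $\sO_p$ form a ring $F_p$, and $\Fr(A_k)\subseteq M_r(F_p)$. Filter $F_p$ by
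\[
\deg'\Bigl(\sum f_j\varpi^j\Bigr)=-\min_j\,(i\operatorname{ord}_pf_j+j).
\]
This is a ring filtration, by the bound on the orders of the $\delta_j^\pm$. Its associated graded ring is generated by the symbols of $\varpi^{\pm1}$ and of $z=-x\varpi^{-i}$, and is $\CC[z][t,t^{-1};z\mapsto z+1]$ with $t=\varpi^{-1}$. Microlocalising at all nonzero homogeneous elements embeds $F_p$ in a local skew field $F'$ with $\gr F'=\CC(z)[t,t^{-1};z\mapsto z+1]$. The map $A\to M_r(F')$ is admissible, because $\deg'=\deg$ on $A_k$. Now apply the last part of Proposition~\ref{prop:extract}, and Lemma~\ref{lem:normalform}(1).
\end{proof}

%%%%%%%%%%%%%%%%%
\section{Algebras with an elliptic divisor}\label{ELLIPTIC}

For the rest of the paper we fix an elliptic divisor at infinity $D\subseteq M_r\bigl(K((t^{-1};\sigma))\bigr)$. Thus $K$ now denotes $\CC(E)$, and every $\sigma$-orbit on $E$ is infinite. Put
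\[
B=\gr A\subseteq Q=M_r(K)[t,t^{-1};\sigma].
\]
By Lemma~\ref{lem:order}(1), $B$ is a graded order in $Q$. We do not yet know that $B$ is finitely generated, or even that each $B_n$ is finite dimensional. In this section we determine $B$, by methods close to those of \cite{AS,AS2}, and then improve it by enlarging $A$.

By Lemma~\ref{lem:order}(1), there are $m>0$ and a subspace $S_1=H^0(\mc M)t^m$, where $\mc M\subset K$ is an invertible sheaf of degree $3$, such that $M_r(S_1)$ and $M_r(S_1t)$ lie in $B$. Put $S_i=S_1^i$. Fix $0\neq a\in S_1$ and put $a'=at$.

\begin{lemma}\label{lem:poles}
There are a finite union $\mathbb O$ of $\sigma$-orbits and a constant $c$ with the following property. For every homogeneous $y_0t^n\in B$, the entries of $y_0$ have poles only on $\mathbb O$, and of order at most $c$.
\end{lemma}

\begin{proof}
The zeros and poles of the coefficients of $a^n$, for $n\in\ZZ$, lie on finitely many orbits and have bounded order. After multiplying by powers of $a'$, it therefore suffices to treat the matrices $\phi=ya^{-n}$ with $y\in B_{mn}$. Suppose that the assertion fails for these. Then there is a sequence $\phi_1,\phi_2,\dots$ of them such that each has, on some $\sigma^m$-orbit, a pole of higher order than any of its predecessors has on that orbit. Looking at the outermost such pole shows that the matrices $\sigma^{mi}(\phi_h)$, for all $i$ and $h$, are linearly independent over $\CC$.

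Write $\phi_h=y_ha^{-n_h}$. The elements $a^iy_ha^{i'}=\sigma^{mi}(\phi_h)a^{i+i'+n_h}$ of $B$ are then linearly independent. If $a$ lifts to $V^j$, taking $h\le s$ and $i+i'\le n$ gives $sn^2/2\le\gamma(jn+O(1))^2$. This is absurd for $s>2\gamma j^2$.
\end{proof}

If $\mc V\subset K^rt^i$ and $\mc W\subset K^rt^{i+n}$ are vector bundles of rank $r$ on $E$, we identify $\Hom(\mc V,\mc W)$ with $\{y\in Q_n:\mc Vy\subseteq\mc W\}$.

\begin{proposition}\label{prop:structure}
There are an invertible sheaf $\mc L\subset K$ of degree $d>0$ and rank $r$ bundles $\mc V_n\subseteq\mc V'_n\subset K^rt^n$, for $n\in\ZZ$, with the following properties:
\begin{enumerate}
\item $\mc V_{n+1}=\mc Lt\mc V_n$ and $\mc V'_{n+1}=\mc Lt\mc V'_n$;
\item $B$ is contained in both $\wt B=\bigoplus_n\Hom(\mc V_0,\mc V_n)$ and $\wt B'=\bigoplus_n\Hom(\mc V'_0,\mc V'_n)$;
\item $B_n=\Hom(\mc V'_0,\mc V_n)$ for $n\gg0$.
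\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the bundles.} Enlarge $\mathbb O$ to contain the supports of the divisors of $\mc M$ and $a$, and fix $p\in\mathbb O$. A \emph{chain} is a sequence of $\sO_p$-lattices $\Lambda_n\subset K^rt^n$ with $\Lambda_nB_i\subseteq\Lambda_{n+i}$, lying between two fixed scalar multiples of $\sO_p^rt^n$. By Lemma~\ref{lem:poles}, the lattices $\sum_i\sO_p^rt^iB_{n-i}$ form a chain.

For $|n|\gg0$, the elements $a$ and $a'$ act on $K^rt^n$ through units of $\sO_p$. So any chain satisfies $\Lambda_{n+i}\supseteq\Lambda_nM_r(\CC)t^i$ for $i=m,m+1$. Being bounded, it therefore equals a fixed scalar multiple of $\sO_p^rt^n$ for $n\ll0$, and another for $n\gg0$. Replace our chain by the subchain $\Lambda$ generated by its terms with $n\ll0$, and put
\[
\Lambda'_n=\{v\in K^rt^n:vB_i\subseteq\Lambda_{n+i}\text{ for all }i\gg0\}.
\]
Then $\Lambda'$ is a chain containing $\Lambda$. The two agree for $n\gg0$, where $a$ acts bijectively. They also agree for $n\ll0$, since there $\Lambda_nB_i$ generates $\Lambda_{n+i}$ for all large $i$.

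Left multiplication by $t^i$ carries these chains to chains at the other points of the orbit of $p$. At each such point, multiply both chains by a power of the local parameter, chosen so that the term with $n=0$ is the standard lattice at almost all points. Do this for each orbit in $\mathbb O$, and use the standard lattices elsewhere. The resulting bundles satisfy (1) for some invertible $\mc L$, and they satisfy (2). Also $d>0$, since $\dim B_n$ is unbounded for $n>0$. The definition of $\Lambda'$ gives $B_n\subseteq\Hom(\mc V'_0,\mc V_n)$ for $n\gg0$.

\emph{Step 2: generation.} We claim that there is a finite set $Y$ of homogeneous elements of $B$ such that, for $n\gg0$, the sheaf $\sHom(\mc V'_0,\mc V_n)$ is generated by those spaces
\begin{equation}\label{eq:words}
M_r(S_i)\,y\,M_r(S_j),\qquad y\in Y,\quad i,j\geq0,
\end{equation}
that have degree $n$. Here $M_r(S_0)$ is to be read as $\CC$.

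Along the orbit of $p$, the stalks of this sheaf are the modules $\Hom(\Lambda'_h,\Lambda_{h+n})$ for $h\in\ZZ$. For $|h|\gg0$, the space $M_r(S_1)$ generates $\Hom(\Lambda_h,\Lambda_{h+m})$. For each pair of residues modulo $m$, choose $h_1\ll0\ll h_2$ with those residues, and finitely many elements of $B$ that generate $\Hom(\Lambda_{h_1},\Lambda_{h_2})$. For a suitable constant $c'$, these account for all stalks with $h<-c'$ and $h+n>c'$. For each value of $h+n$ in $[-c',c']$, and each residue of $n$, finitely many further elements suffice, because $\Lambda$ is generated from the far left. The same holds for each value of $h$ in $[-c',c']$, by the definition of $\Lambda'$. All remaining stalks, including those off $\mathbb O$, are generated using $y=(a')^e$ with $1\le e\le m$. This proves the claim.

\emph{Step 3: global sections.} Call a coherent subsheaf $\mc G\subset Q_n$ \emph{full} if $H^0(\mc G)\subseteq B_n$. If $\mc G$ and $\mc G'$ are full and $H^1(\mc G\cap\mc G')=0$, then $\mc G+\mc G'$ is full. A product of complete linear systems of degree at least $3$ on $E$ is complete. So the sheaves generated by \eqref{eq:words} are sums of full line bundles, each generated by a space $S_izS_j$, where $z$ runs through a fixed finite subset of $Q$. These line bundles have degree $3n/m+O(1)$.

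Choose $1\le e\le m$ with $e\equiv n$ modulo $m$, and let $\mc G_i$ be the sheaf generated by $M_r(S_i(a')^eS_j)$, where $m(i+j)+(m+1)e=n$. Each $\mc G_i$ is full, and $\mc G_i\cap\mc G_{i+1}$ has bounded colength in $\mc G_{i+1}$. Likewise, each of the line bundles above meets some $\mc G_i$ in a subsheaf of bounded colength. For $n\gg0$ we can therefore add the $\mc G_i$ one at a time, and then the line bundles, without losing fullness. So $\sHom(\mc V'_0,\mc V_n)$ is full.
\end{proof}

\begin{corollary}\label{cor:noeth}
The algebra $B$ is connected graded and noetherian, and $\wt B/B$ is a finitely generated right $B$-module with bounded Hilbert function.
\end{corollary}

\begin{proof}
As $d>0$, the ring $\wt B$ is left bounded and has finite dimensional components. So $A_{\le0}$ is a finite dimensional domain, and equals $\CC$. Let $b\in B_i$ be regular, and let $\mc T$ be the cokernel of $b:\mc V'_0\to\mc V'_i$. Then $(B/bB)_n=\Ext^1(\mc T,\mc V_n)$ for $n\gg0$. As all orbits are infinite, $a:\mc V_n\to\mc V_{n+m}$ is an isomorphism along the support of $\mc T$ for $n\gg0$. So $B/bB$ is a finitely generated $\CC[a]$-module. Every essential graded right ideal contains such a $b$, and hence $B$ is right noetherian. The argument on the left is symmetric. For the last assertion, take $\mc T=\mc V'_0/\mc V_0$.
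\end{proof}

When $\mc V'_0\ne\mc V_0$, the ring $B$ is essentially an idealiser, and it does not reduce well modulo $p$. The next result removes this difficulty. For subalgebras of a Sklyanin algebra, results of this kind are proved in \cite{RSS1} using the ambient ring, which is not available here.

\begin{proposition}\label{prop:enlarge}
Let $A^\sharp=\{x\in D:\mf ax\subseteq A\text{ for some ideal $\mf a$ of finite codimension in }A\}$. Then $A^\sharp$ is an algebra, and $\gr A^\sharp$ is a subalgebra of finite codimension in $\wt B$.
\end{proposition}

\begin{proof}
Products of ideals of finite codimension in $A$ have finite codimension, so $A^\sharp$ is an algebra.

For $n\gg0$, the ideal $B_{\geq n}$ is a right ideal of $\wt B$ and a left ideal of $\wt B'$. In each of these rings it generates an ideal of finite codimension, because $\sigma$ has no finite orbits. Hence, by \cite{Mu}, the categories of graded left modules modulo torsion over $B$ and over $\wt B$ are equivalent. The same holds for right modules over $B$ and $\wt B'$. By \cite{AV} and \cite[Theorem~4.5]{AZ}, each of these categories is equivalent to that of quasi-coherent sheaves on $E$. We use two consequences.
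\begin{enumerate}
\item[(a)] The saturation of the left module $B$ is $\wt B$, and $H^1(B[n])=0$ for $n\gg0$.
\item[(b)] The right module $Y=\wt B/B$ corresponds to a sheaf of finite length, whose support is translated by the shift. So $\bigoplus_n\Hom(Y,Y[n])$, computed modulo torsion, is finite dimensional.
\end{enumerate}
If $\mf ax\subseteq A$, then $\gr\mf a$ multiplies the symbol of $x$ into $B$. Thus $\gr A^\sharp\subseteq\wt B$, by (a).

For the converse, let $R=\bigoplus A_{\le n}g^n$ be the Rees ring. It is noetherian, since $R/gR=B$. Let $\wt R(s)$ be the saturation of the left module $R/g^sR$, and let $Y(s)$ be its quotient by $R/g^sR$. Both are bimodules. By (a), in large degrees the map $\wt R(s+1)\to\wt R(s)$ is surjective, and $Y(s+1)\to Y(s)$ is surjective with kernel $Y[-s]$. Put
\[
J=\{x\in R:\dim xY(s)<\infty\text{ for all }s\}.
\]
This is a graded ideal. Suppose that $x\in R_n$ acts as zero on $Y(s)$ in large degrees, but not on $Y(s+1)$. As $x$ commutes with $g$, it induces a nonzero map $Y\to Y[n-s]$ of right modules modulo torsion. By (b), $\dim R_n/J_n$ is therefore bounded. So the image of $J$ in $A=R/(g-1)R$ has finite codimension.

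The left ideal $J$ is finitely generated, so it kills $Y(s)$ in large degrees. Therefore each element of $\wt B_n$, for $n\gg0$, lifts to an element of $\wt R(s)$ that defines a left module map $J\to R/g^sR$. The right module $\Ext^1_R(J,R)$ is finitely generated, so its $g$-torsion is killed by $g^{s-1}$ for some $s$. For this $s$, any map $J\to R/gR$ that lifts to $R/g^sR$ also lifts to $R$. A map $J\to R$ is right multiplication by a fraction. So every nonzero element of $\wt B_n$, for $n\gg0$, is the symbol of an element of $A^\sharp$.
\end{proof}

%%%%%%%%%%%%%%%%%
\section{Reduction to positive characteristic}\label{REDUCTION}

The algebra $A^\sharp$ is finitely generated, has quadratic growth and has quotient ring $D$. So we replace $A$ by $A^\sharp$ and assume from now on that $B$ has finite codimension in $\wt B$. Then there is an integer $\delta$ with
\begin{equation}\label{eq:hilb}
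\dim A_{\le n}=r^2d\,\frac{n(n+1)}2-\delta\qquad\text{for }n\gg0.
\end{equation}
Let $R$ be the Rees ring of $A$, with its central element $g$.

Choose a finitely generated subring $O\subset\CC$ over which $E$, a point of order two, $\sigma$, $\mc L$ and $\mc V_0$ are defined. After enlarging $O$, the algebra $B$ has an $O$-form $B_O$ with projective components, which is given in large degrees by the same formula as $\wt B$. It is noetherian by \cite[Theorem~4.5]{AZ}, and so it is finitely presented. Lift its generators to $R$, and enlarge $O$ so that the finitely many relations lift with coefficients in $O$. The $O$-algebra $R_O$ generated by $g$ and these lifts then satisfies $R_O/gR_O=B_O$, and so it has projective components.

The maximal ideals $\mf p$ of $O$ with prime residue field $\FF_p$ are Zariski dense. For such a $\mf p$, a subscript $\mf p$ denotes base change to $\FF=\overline{\FF}_p$. We discard proper closed subsets of $\Spec O$ without comment, so $p$ is large. The reduction of $\sigma$ has finite order $e=e(\mf p)$. This is prime to $p$, because it divides $|E(\FF_p)|$, which is even and less than $2p$.

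Take an ultrafilter on the set of these $\mf p$ that contains every nonempty open subset. The ultraproduct of the fields $\FF$ is isomorphic to $\CC$ over $O$. This gives an identification
\begin{equation}\label{eq:ultra}
A=\bigcup_n\ \bigl(\text{the ultraproduct of the spaces }(A_{\mf p})_{\le n}\bigr),
\end{equation}
which respects products, degrees and symbols.

Fix $\mf p$, and put $E'=E_{\mf p}/\langle\sigma\rangle$. Let $\mc L'$ be the norm of $\mc L$ to $E'$, which has degree $d$. The centre of $\wt B_{\mf p}$ is $\bigoplus_iH^0(E',\mc L'^i)$, with the $i$th summand in degree $ie$. Over the corresponding punctured cone $C^\circ$, the ring $B_{\mf p}$ defines an Azumaya algebra $\mc R_1$ of degree $re$, whose ring of global sections is $\wt B_{\mf p}$. A central element of $B_{\mf p}$ has a $p$-power that lifts to a central element of $R_{\mf p}/g^sR_{\mf p}$. Inverting such homogeneous elements gives sheaves of graded algebras $\mc R_s$ on the underlying space of $E'$. The next lemma uses the Poisson bracket argument of Hayashi, in the way it is used in \cite[Section~2]{Ra}.

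\begin{lemma}\label{lem:centre}
The centre $\mc Z_s$ of $\mc R_s$ is a flat deformation of $\mc Z_1=\sO_{C^\circ}$ over $\FF[g]/(g^s)$, and $\mc R_s$ is Azumaya of degree $re$ over $\mc Z_s$.
\end{lemma}

\begin{proof}
It suffices to show, by induction on $s$, that $\mc Z_s\to\mc Z_1$ is surjective. Given a local section $z$ of $\mc Z_1$, choose a lift $\wt z\in\mc R_{s+1}$ that is central modulo $g^s$. Then $\partial_z=g^{-s}[\wt z,-]$ is a derivation of $\mc R_1$. The formula $\{z,z'\}=\partial_z(z')$ does not depend on the lifts, and defines a bivector field on $C^\circ$ of degree $-s$. But $\wedge^2T_{C^\circ}$ has a nowhere vanishing section of degree zero, and $C^\circ$ has no nonzero functions of negative degree. So the bracket vanishes. Thus $\partial_z$ kills the centre of the Azumaya algebra $\mc R_1$, and is locally inner, say $\partial_z=[w,-]$. Then $\wt z-g^sw$ is central.
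\end{proof}

Put $\wh R=\bigoplus_n\varprojlim_sH^0(\mc R_s)_n$, and define $\wh Z$ in the same way from the $\mc Z_s$. Then $\wh Z$ is the centre of $\wh R$, and
\[
R_{\mf p}\subseteq\wh R,\qquad B_{\mf p}\subseteq\wh R/g\wh R\subseteq\wt B_{\mf p},\qquad\wh Z/g\wh Z\subseteq\bigoplus_iH^0(E',\mc L'^i).
\]
By Lemma~\ref{lem:centre}, the reduced norm gives multiplicative homogeneous polynomial maps $\Nrd:\wh R_n\to\wh Z_{nre}$. We use these in a count modelled on the proof of Tsen's theorem.

\begin{proposition}\label{prop:r=1}
We have $r=1$.
\end{proposition}

\begin{proof}
Suppose that $r>1$. We have $\dim\wh Z_{nre}\le1+d\,nr(nr+1)/2$. By \eqref{eq:hilb}, $\dim A_{\le n}$ exceeds this bound by $d(r^2-r)n/2-\delta-1$. So for some $n$, independent of $\mf p$, there exists $0\ne x\in(A_{\mf p})_{\le n}$ with $\Nrd(xg^n)=0$.

An element with regular symbol has nonzero norm. So $\gr(xA_{\mf p})$ contains no regular homogeneous element, and each of its components spans a space of dimension at most $r(r-1)$ over $\FF(E)$. The sheaf $\sHom(\mc V_0,\mc V_i)$ embeds in a direct sum of copies of a line bundle of degree $di+c$, with $c>0$ independent of $i$ and $\mf p$. Hence
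\[
\dim x(A_{\mf p})_{\le m}\le\sum_{i=0}^{m+n}r(r-1)(di+c).
\]
For some $m$, again independent of $\mf p$, this is less than $\dim A_{\le m}$. So $xy=0$ for some $0\neq y\in(A_{\mf p})_{\le m}$. By \eqref{eq:ultra}, $A$ is not a domain, which is a contradiction.
\end{proof}

Next we blow up a point, as in \cite{RSS1}, so as to avoid the projective plane.

\begin{lemma}\label{lem:not9}
We may assume that $d\neq9$.
\end{lemma}

\begin{proof}
Suppose that $d=9$. Choose $q\in E$ whose orbit avoids the divisors of $\mc L$ and $\mc V_0$, and the countably many poles of the coefficients of elements of $A\subset K((t^{-1};\sigma))$. Then $A$ acts on the space of series $\sum_{i\le n}c_i\epsilon_i$, with $c_i\in\CC$, by $\epsilon_i\cdot ft^j=\sigma^i(f)(q)\,\epsilon_{i+j}$. Let $A'$ be the stabiliser of the subspace of series with $n\le0$.

The space $A'_{\le n}$ is cut out of $A_{\le n}$ by $n(n+1)/2$ linear conditions, and symbols of degree $n$ in $A'$ vanish at $n$ consecutive points of the orbit. Comparing these two counts shows that $\gr A'$ has finite codimension in the ring defined by $\mc L(-q)$, for which $d=8$. If some $x\in A$ were not in $\Fr(A')$, then $A'+xA'$ would be a direct sum, and its growth would give $2\cdot8\le9$. So $\Fr(A')=D$, and we replace $A$ by $A'$.
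\end{proof}

From now on $r=1$ and $d\ne9$. Thus $A_{\mf p}$ is a domain, and $\deg$ extends to $D_{\mf p}=\Fr(A_{\mf p})$. Put $Z=\Proj\wh Z$, let $\mc A(n)$ be the sheaf on $Z$ defined by $\wh R[n]$, and put $\mc A=\mc A(0)$.

\begin{lemma}\label{lem:surface}
The scheme $Z$ is a normal projective surface. It contains $E'$ in its smooth locus as an ample divisor, with $E'^2=d$. The sheaf $\mc A$ is a reflexive order in $D_{\mf p}$, which has degree $e$ over its centre $\FF(Z)$. This order is Azumaya away from $E'$ and the singular points of $Z$, and its ramification along $E'$ is the cyclic cover $E_{\mf p}\to E'$. Finally, $H^0(\mc A(n))=\wh R_n$ and $\chi(\mc A)\geq-\delta$.
\end{lemma}

\begin{proof}
The norms of homogeneous elements of $B_{\mf p}$ of positive degree have no common zero on $C^\circ$. By the graded Nakayama lemma, $\wh R$ is therefore finite over a finitely generated subalgebra of $\wh Z$. It is a domain, and it has the same quotient ring as $R_{\mf p}$ because $\dim\wh R_n/(R_{\mf p})_n$ is bounded.

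Taking the centre commutes with completion. So the formal neighbourhood of the locus $g=0$ in the punctured spectrum of $\wh Z$ is given by the $\mc Z_s$. Taking degree zero parts, $Z$ is smooth along the curve $E'$ cut out by $g^e$, and this curve is ample with normal bundle $\mc L'$. Moreover $\mc A/\mc A(-1)=\sO_{E_{\mf p}}$ and $\mc A(e)=\mc A\otimes\sO(E')$, which gives the ramification along $E'$. By Lemma~\ref{lem:centre}, $\mc A$ is Azumaya in a punctured neighbourhood of $E'$.

As $E'$ is ample, $Z$ is smooth and $\mc A$ is Azumaya at all but finitely many points of $Z\smallsetminus E'$. Passing to the normalisation and to reflexive hulls changes nothing near $E'$, so the sections of the resulting sheaves still lie in $\wh R$. Hence $Z$ is normal, and $\mc A(n)$ is reflexive with $H^0(\mc A(n))=\wh R_n$. At a smooth point of $Z\smallsetminus E'$, the order $\mc A$ is then locally free, and so is Azumaya. Finally, the polynomial $\chi(\mc A(ne))$ in $n$ exceeds $d\,ne(ne+1)/2-\delta$ by a nonnegative constant, and we put $n=0$.
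\end{proof}

We can now prove the main result of the section. Its point is that the bound $n$ does not depend on $\mf p$.

\begin{proposition}\label{prop:ruling}
There is an integer $n$ such that, for each $\mf p$, there is a subalgebra $A_{\mf p}\subseteq\Lambda_{\mf p}\subseteq D_{\mf p}$ with the following properties.
\begin{enumerate}
\item The elements of $\Lambda_{\mf p}$ of degree at most zero form a field.
\item That field contains a subspace $X$ whose symbols generate a subfield of $\FF(E)$ of index at most two, such that $Xy\subseteq(A_{\mf p})_{\le n}$ for some $0\ne y\in(A_{\mf p})_{\le n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho:\wt Z\to Z$ be the minimal resolution, with canonical class $K_{\wt Z}$. The divisor $E'$ is nef and $K_{\wt Z}\cdot E'=-d<0$. So $\wt Z$ is birationally ruled.

\emph{Case 1: $\wt Z$ is rational.} Since $H^1(K_{\wt Z})=0$, the trivialisation of $K_{E'}$ extends to a section of $K_{\wt Z}+E'$. Its divisor misses $E'$, so is exceptional. It meets every exceptional curve nonnegatively, so is zero. Thus $-K_{\wt Z}=E'$, and $Z$ has only rational double points, with at most eight exceptional curves in all. As $d\ne9$, we have $\wt Z\neq\PP^2$. So there is a morphism $\phi:\wt Z\to\PP^1$ whose generic fibre is a projective line over $K_0=\FF(\PP^1)$, and $E'$ has degree two on this fibre.

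As $p$ is large, each complete local ring of $Z$ at a singular point is the ring of invariants of a finite subgroup of $SL_2$ of order prime to $p$. Such a group has trivial Schur multiplier, so the punctured spectrum has trivial Brauer group. Thus the completion of $\mc A$ is $\End(N)$ for a reflexive module $N$. By \cite{AVe}, the sheaf $\mc N=\rho^*N/\text{torsion}$ is a globally generated vector bundle with $\rho_*\mc N=N$ and $H^1(\mc N^\vee)=0$. Hence $H^1(\mc N^\vee\otimes\mc N)=0$. Glueing the sheaves $\mc N^\vee\otimes\mc N$ to $\mc A(n)$ gives sheaves $\wt{\mc A}(n)$ on $\wt Z$ with $R\rho_*\wt{\mc A}(n)=\mc A(n)$. The order $\wt{\mc A}=\wt{\mc A}(0)$ is Azumaya away from $E'$.

Let $\Lambda_n$ be the space of sections of $\wt{\mc A}(n)$ on the generic fibre of $\phi$, and put $\Lambda_{\mf p}=\bigcup\Lambda_n$. Then $\Lambda_0$ is a finite dimensional domain over $K_0$. So it is a field, by Tsen's theorem, and its degree over $K_0$ is at most $e$. This proves (1). By the formula for the discriminant of a tamely ramified order, $\wt{\mc A}$ has rank $e^2$ and degree $-e(e-1)$ on the generic fibre. So it has Euler characteristic $e$ there. Consequently $[\Lambda_0:K_0]=e$, and $R^1\phi_*\wt{\mc A}$ is a torsion sheaf. Since $[\FF(E):K_0]=2e$, the symbols of $\Lambda_0$ form a subfield of index two in $\FF(E)$, and $\dim_{\Lambda_0}\Lambda_n\le2n+1$.

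The curve $\Gamma=\Spec\phi_*\wt{\mc A}$ is integral and projective, with function field $\Lambda_0$. As $R^1\phi_*\wt{\mc A}$ is torsion,
\[
\chi(\sO_\Gamma)\geq\chi(\wt{\mc A})=\chi(\mc A)\geq-\delta.
\]
So $\Gamma$ has arithmetic genus at most $\delta+1$. Fix a smooth point $x\in\Gamma$, and put $m=2\delta+3$ and $X=H^0(\Gamma,\sO(mx))$. Then $X$ generates $\Lambda_0$.

The sheaf $\phi_*\wt{\mc A}(n)$ is a torsionfree left $\sO_\Gamma$-module of rank at most $2n+1$. Requiring a section $y$ to vanish to order $m$ at $x$ therefore imposes at most $m(2n+1)$ conditions, and it ensures that $Xy$ consists of sections. Requiring in addition that $y$ and $Xy$ lie in $(A_{\mf p})_{\le n}$ imposes a number of conditions that is bounded independently of $n$ and $\mf p$. By \eqref{eq:hilb}, (2) holds for some $n$ independent of $\mf p$.

\emph{Case 2: $\wt Z$ is irrational.} The base of the ruling $\phi$ is dominated by $E'$, so has genus one. Let $m$ be the degree of $E'$ on a fibre. Contract $\wt Z$ to a $\PP^1$-bundle, and let $0\le m_i\le m$ be the multiplicities of the images of $E'$ at the points that are blown up. On a $\PP^1$-bundle over an elliptic curve, a class $H$ of fibre degree $m$ satisfies $H^2=-m\,(K\cdot H)$. On $\wt Z$ this becomes $d=md+\sum m_i(m-m_i)$. Hence $m=1$, and $E'$ is a section. A reducible fibre would contain a $(-1)$-curve disjoint from $E'$, contrary to the minimality of $\rho$. So $\wt Z$ is a $\PP^1$-bundle.

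Apply Faddeev's reciprocity law \cite[Section~6.4]{GSz} to $D_{\mf p}$ on the generic fibre. It shows that $D_{\mf p}$ is ramified along a second horizontal curve $G$. This curve must be exceptional, so it is the negative section, and $G^2=-d$. The residue along $G$ is opposite to that along $E'$. So the valuation along $G$ extends to a valuation $w$ of $D_{\mf p}$, with value group $\ZZ$, ramification index $e$ and residue field $\FF(E)$. The elements of $A_{\mf p}$ are integral near $G$, so $w\geq0$ on $A_{\mf p}$.

Let $\Lambda_{\mf p}$ consist of the $x\in D_{\mf p}$ with $w(x)\geq0$ that lie in $\mc A$ at all points of the generic fibre other than $E'$ and $G$. For $0\neq x\in\Lambda_{\mf p}$, the function $\Nrd x$ on the generic fibre has order $-\deg x$ at $E'$, has order $w(x)$ at $G$, and is regular elsewhere. So $\deg x\geq w(x)\geq0$, and if $\deg x=w(x)$ then $x$ is a unit at all the other points. In particular, the elements of degree at most zero form a division ring, which embeds in $\FF(E)$. This proves (1).

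Take finitely many elements of $A_{\mf p}$ with $w=i$, and let $\mc N$ be the line bundle on $E_{\mf p}$ generated by their leading terms along $G$. The $e$-fold products of these elements are integral over $\sO(-iG)$, and their leading terms generate a line bundle of degree $e\deg\mc N$. So $e\deg\mc N\le edi$, and $h^0(\mc N)\le\max(1,di)$. By \eqref{eq:hilb}, the space
\[
W=\{x\in(A_{\mf p})_{\le n}:w(x)\geq n\}
\]
therefore has dimension at least $dn-\delta-1$. Its nonzero elements have $\deg x=w(x)=n$. So, for $0\neq y\in W$, the space $X=Wy^{-1}$ lies in the field of (1). Its symbols form a linear system of vector space dimension at least $dn-\delta-1$ and degree at most $dn$. For $n$ large, independently of $\mf p$, such a system is birational. This proves (2).
\end{proof}

%%%%%%%%%%%%%%%%%
\section{Sklyanin division rings}\label{SKLYANIN}

We now return to characteristic zero and identify $D$. The dihedral symmetry that appears here has a finite dimensional counterpart in \cite{VB2}.

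\begin{theorem}\label{thm:elliptic}
Suppose that $A$ has an elliptic divisor at infinity $D\subseteq M_r\bigl(K((t^{-1};\sigma))\bigr)$. Then $r=1$, and $D$ is isomorphic to $K(t;\sigma)$ or to $K(t;\sigma)^\theta$.
\end{theorem}

\begin{proof}
We have $r=1$, by Proposition~\ref{prop:r=1}. By \eqref{eq:ultra}, $D$ embeds in the ultraproduct of the $D_{\mf p}$. Let $\Lambda$ be its intersection with the ultraproduct of the $\Lambda_{\mf p}$. By Proposition~\ref{prop:ruling}, $\Lambda$ contains $A$, and its elements of degree at most zero form a field $K_1$ whose symbols have index at most two in $K$. In particular, $\Lambda$ has no nonzero element of negative degree. By Lemma~\ref{lem:normalform}(1), we may conjugate $D$ so that $K_1\subseteq K$. Thus $K_1=K^H$ for a group $H$ of order at most two.

Let $K_1\otimes K_1$ act on $K((t^{-1};\sigma))$ by left and right multiplication. The annihilator $\mf c_j$ of $Kt^j$ is a maximal ideal, and $\mf c_i=\mf c_j$ if and only if $H\sigma^iH=H\sigma^jH$. If $x\in\Lambda$ has degree $n$, then the elements of $\mf c_nx$ have smaller degree. By induction,
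\[
\mf c_0\mf c_1\cdots\mf c_n\,x=0.
\]
So $\Lambda$ is the direct sum of its subspaces killed by the distinct ideals $\mf c_j$ with $j\geq0$.

Suppose first that $H$ consists of translations. Then the $\mf c_j$, for $j\in\ZZ$, are distinct. So $\Lambda$ is a graded subring of $K[t;\sigma]$. It therefore contains $B$, and $D=K(t;\sigma)$.

Otherwise $H=\{1,\iota\}$, where $\iota$ acts on $E$ as $-1$ for a suitable origin. Then $\mf c_i=\mf c_j$ if and only if $i=\pm j$. Hence
\[
\Lambda=K_1\oplus\bigoplus_{j\geq1}\Lambda(j),\qquad\text{where }\Lambda(j)\subseteq Kt^j\oplus Kt^{-j},
\]
and so $D\subseteq K(t;\sigma)$. For $j\gg0$ we have $\Lambda(j)\ne0$, since $B_j\neq0$. If $K\subseteq D$, then $D$ contains each term of each element of $\Lambda$, and again $D=K(t;\sigma)$. So assume that $D\cap K=K_1$.

For $j\geq1$, the fields $K_1$ and $\sigma^j(K_1)$ generate $K$. An element of $K_1\otimes K_1$ that acts on $Kt^j$ as $f$ acts on $Kt^{-j}$ as $\iota(f)$. Also $\Lambda(j)\cap Kt^{-j}=0$. Therefore, whenever $\Lambda(j)\ne0$, we have
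\[
\Lambda(j)=\{x+\theta(x):x\in Kt^j\},\qquad\text{where }\theta(ft^j)=\iota(f)c_jt^{-j}
\]
for some $c_j\in K$. Moreover $c_j\neq0$, because $K\not\subseteq D$.

Let $x\in Kt^i$ and $y\in Kt^j$, where $\Lambda(i)$ and $\Lambda(j)$ are nonzero. The component of $(x+\theta x)(y+\theta y)$ in $\Lambda(i+j)$ shows that $\theta(xy)=\theta(x)\theta(y)$. So $\theta$ extends to an automorphism of $K[t,t^{-1};\sigma]$ that restricts to $\iota$ on $K$. For $i>j$, the component in $\Lambda(i-j)$ shows that $\theta(x\theta(y))=\theta(x)y$. Hence $\theta^2=1$.

The ring $\Lambda$ lies in $K[t,t^{-1};\sigma]^\theta$. Any element of this fixed ring multiplies $\Lambda(j)$ into $\Lambda$ for $j\gg0$, and so lies in $D$. Taking invariants under a group of order two commutes with taking the quotient ring, and so $D=K(t;\sigma)^\theta$.

It remains to normalise $\theta$. Write $\theta(t)=ct^{-1}$. The equation $\theta^2=1$ says that $c$ is fixed by the involution $\iota\sigma$. By Tsen's theorem, $c^{-1}=f\cdot\iota\sigma(f)$ for some $f\in K$. Replacing $t$ by $\sigma(f)t$ gives $\theta(t)=t^{-1}$, as required.
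\end{proof}

\begin{remark}\label{rem:final}
By Theorems~\ref{thm:divisor} and~\ref{thm:elliptic}, Artin's conjecture for complex domains of quadratic growth is reduced to cases (2) and (3) of Theorem~\ref{ithm:A}. In those cases $\sigma$ has fixed points, and the proof of Lemma~\ref{lem:poles} gives no control over the poles there. Geometrically, these are the points where further components of the curve at infinity can be attached. We do not know how to construct a noetherian associated graded ring in that situation, nor how to prove that $r=1$.

Our methods also do not cover domains of GK-dimension two whose growth is not bounded by a quadratic, or graded domains of dimension three that have no affine piece of quadratic growth.
\end{remark}

\end{document}
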